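\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\varepsilon}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\ord}{ord}

\title{A sharp Thue--Siegel inequality for a class of hypergeometric\\ functions and effective irrationality measures of $G$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $x_0$ be a rational number with large denominator $H$, and write $|x_0|=H^{-\lambda}$. Kawashima and Po\"els obtained effective irrationality measures for the values ${}_2F_1(1,a;c;x_0)$. Asymptotically, their theorem requires $\lambda>1/2$ and gives the exponent $2\lambda/(2\lambda-1)$. We prove the smaller effective exponent $2/\lambda+\ee$ for every $\lambda>0$. Outside the binomial case, our inequality holds uniformly for algebraic points of any degree, and we show that in this setting the exponent $2/\lambda$ is best possible. At rational points we obtain the same effective exponent for the irrational values of every $G$-function with rational coefficients.
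\end{abstract}

\section{Introduction}

A real number $\mu$ is an \emph{effective irrationality measure} of $\theta$ if one can compute a constant $c_0>0$ such that $|\theta-p/q|\ge c_0q^{-\mu}$ for all integers $p$ and $q\ge1$. Roth's theorem provides every exponent $\mu>2$ for irrational algebraic numbers, but with no way of computing $c_0$. The situation is the same for the recent theorems which give the irrationality exponent $2$ for $\pi$ \cite{OA} and for logarithms of rational numbers \cite{LJZ,Ch26}. This article is about effective measures.

\medskip

Given rational numbers $\alpha,\gamma,\delta$, consider the series
\begin{equation}\label{eq:f}
f(z)=\sum_{k=0}^\infty\frac{\prod_{i=1}^k(\alpha i-\delta)}{(\gamma+2)_k}\,\frac1{z^{k+1}},
\qquad (y)_k=y(y+1)\cdots(y+k-1).
\end{equation}
By means of explicit Pad\'e approximants, M.~Kawashima and A.~Po\"els \cite[Theorem~2.1]{KP} attach two quantities $Q$ and $E$ to a rational number $\beta$. When $E>1$, they obtain the effective irrationality measure $1+\log Q/\log E$ for $f(\beta)$. For $\alpha=0$ they find the optimal exponent $2$, so we suppose $\alpha\neq0$. Let $H$ be the denominator of $\alpha/\beta$ and write $|\alpha/\beta|=H^{-\lambda}$. For fixed $\alpha,\gamma,\delta$, one has $\log Q=\log H+O(1)$ and $\log E=(2\lambda-1)\log H+O(1)$. For large $H$, their hypothesis and their exponent thus become
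\begin{equation}\label{eq:old}
\lambda>\frac12\qquad\text{and}\qquad \frac{2\lambda}{2\lambda-1}+o(1).
\end{equation}
The works of K.~Alladi and M.~L.~Robinson \cite{AR} and of A.~Heimonen, T.~Matala-aho and K.~V\"a\"an\"anen \cite{HMV} rest on approximants of the same kind. We replace \eqref{eq:old} by
\begin{equation}\label{eq:new}
\lambda>0\qquad\text{and}\qquad \frac2\lambda+o(1).
\end{equation}
The new exponent is strictly smaller than the old one for $1/2<\lambda<1$.

\medskip

The closest earlier result is due to E.~Bombieri and J.~Mueller \cite{BM}, who reached the exponent $2/\lambda+o(1)$ for the algebraic numbers $\sqrt[r]{a/b}$, by the Thue--Siegel principle of \cite{Bo82}. For transcendental functions, small values of $\lambda$ are classically handled by approximating several powers of the function, as in K.~Mahler \cite{Ma} and Bombieri \cite{Bo81}. Linear forms in logarithms on algebraic groups \cite{Ga} need no condition on $\lambda$, but lead to much larger exponents. For $G$-functions and $\lambda$ close to $1$, see D.~V.~and G.~V.~Chudnovsky \cite{CC} and W.~Zudilin \cite{Zu}. To our knowledge, \eqref{eq:new} is new as an effective measure even for the logarithm. We also extend it to all $G$-functions with rational coefficients, with no independence hypothesis.

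\medskip

One would like to replace $2/\lambda$ by $2$. Our inequality holds for all algebraic points, with constants independent of the degree, and we prove that in this setting the replacement is impossible: $2/\lambda$ is the exact exponent. We do not obtain the effective exponent $2+\ee$ at every rational point. Nor do we improve on \cite{KP} when $\beta/\alpha$ is an integer or has small height.

\medskip

The method is the following. Write $\beta f(\beta)=F(\alpha/\beta)$. In place of a Pad\'e approximant we use a polynomial $P(x,X)$ of degree $k$ in $X$ which belongs to the ideal $(x^n,X-F(x))^J$. If lower order terms are ignored, counting dimensions leads to the exponent
\[
\frac{2\lambda k(k+1)}{J\,\big(2\lambda(k+1)-J-1\big)}.
\]
The case $J=k=1$ is \eqref{eq:old}. The case $J=1$ is approximation to $1,F,\dots,F^k$, and gives about $4/\lambda$ for small $\lambda$. We take $J$ large and $k$ close to $J/\lambda$. Such triangular sets of conditions come from the Thue--Siegel--Dyson method \cite{Bo82,BM}. Here the differential equation of $F$ takes the place of Dyson's lemma. The resulting zero estimate is so precise that the curves $P=0$ also supply the extremal examples.

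\medskip

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:zero} contains the zero estimate, and Section~\ref{sec:den} the arithmetic and analytic bounds. The main theorem and its version over number fields are proved in Section~\ref{sec:proof}. Section~\ref{sec:opt} deals with optimality and Section~\ref{sec:G} with $G$-functions. Numerical comparisons are given in Section~\ref{sec:ex}.

\section{Notation and main result}\label{sec:main}

Let $\alpha,\gamma,\delta\in\Q$ with $\alpha\ne0$, and put
\[
a=1-\delta/\alpha,\qquad c=\gamma+2,\qquad F(x)=\sum_{j=0}^\infty\frac{(a)_j}{(c)_j}x^j,
\]
so that $\beta f(\beta)=F(\alpha/\beta)$. We keep the hypotheses of \cite{KP} on the parameters. They say that $c\geq1$ and that neither $a$ nor $c-a$ is an integer $\le0$. We call \emph{binomial} the case where $c\in\Z$ and $a\notin\Z$. The function $F$ is then algebraic, and this case is covered by Theorem~\ref{thm:G} below. Everywhere else we assume that we are not in the binomial case.

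\begin{theorem}[Main Theorem]\label{thm:main}
There is an effectively computable constant $C_0$, depending only on $\gamma$ and $\delta/\alpha$, with the following property. Let $0<\ee\le1$, let $\beta\in\Q$ with $|\beta|>|\alpha|$, and let $H$ be the denominator of $\alpha/\beta$. Define
\[
h=\log H,\qquad L=\log|\beta/\alpha|,\qquad \lambda=L/h,
\]
and assume
\begin{equation}\label{eq:hyp}
L^2\ge C_0\,\ee^{-3}\,h\log(h+2).
\end{equation}
Then, for all integers $p$ and $q\geq1$,
\[
\Big|\beta f(\beta)-\frac pq\Big|\ge H^{-2500/(\ee\lambda)^2}\,q^{-(2+\ee)/\lambda}.
\]
In particular $f(\beta)$ is irrational, with effective irrationality measure $(2+\ee)/\lambda$.
\end{theorem}

For fixed $\ee$ and $\lambda>0$, condition \eqref{eq:hyp} holds once $H$ is large. It even allows $\lambda$ to tend to $0$ like $(\log\log H/\log H)^{1/2}$. Taking $(\alpha,\delta)=(1,-\gamma)$ and the smallest admissible $\ee$, we get the following.

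\begin{corollary}[shifted logarithmic function]
Let $\gamma\in\Q\cap[0,1)$ and $\beta\in\Q$ with $|\beta|>1$. Define $h$ and $L$ as above, with $\alpha=1$. If $L^2\ge C_0h\log(h+2)$, then $\sum_{k\geq1}\beta^{-k}/(k+\gamma)$ has the effective irrationality measure
\[
\frac hL\left(2+\Big(\frac{C_0\,h\log(h+2)}{L^2}\Big)^{1/3}\right).
\]
\end{corollary}

We write $\hh(\cdot)$ for the absolute logarithmic Weil height. Theorem~\ref{thm:main} follows from a statement over number fields, in which no constant depends on the field.

\begin{theorem}[algebraic points]\label{thm:alg}
Let $K$ be a number field, $\Sigma$ a non-empty set of embeddings $K\hookrightarrow\C$, and $\phi=\#\Sigma/[K:\Q]$. Let $x_0\in K^\times$ and $L>0$ satisfy $|\sigma x_0|\le e^{-L/\phi}$ for all $\sigma\in\Sigma$. Put $h=\hh(x_0)$ and $\lambda=L/h$. If $0<\ee\le1$ and \eqref{eq:hyp} holds, then every $\xi\in K$ satisfies
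\[
\phi\,\log\max_{\sigma\in\Sigma}|F(\sigma x_0)-\sigma\xi|\ \ge\ -\frac{2+\ee}{\lambda}\,\hh(\xi)-\frac{2400}{(\ee\lambda)^2}\,\hh(x_0).
\]
\end{theorem}

The next result shows that the number $2$ cannot be lowered, whatever constant is put in front of $\hh(x_0)$.

\begin{theorem}[optimality]\label{thm:opt}
Let $0<\lambda<1$, $0<\ee<1$ and $B>0$. There exist a number field $K$ and $x_0,\xi\in K$, with $\hh(x_0)\ge B$ and $\hh(\xi)\ge B\,\hh(x_0)$, such that every embedding $\sigma$ of $K$ satisfies
\[
|\sigma x_0|\le e^{-\lambda\hh(x_0)}\qquad\text{and}\qquad
|F(\sigma x_0)-\sigma\xi|\le e^{-(2-\ee)\hh(\xi)/\lambda}.
\]
\end{theorem}

Recall that $G=\sum g_jx^j\in\Q[[x]]$ is a \emph{$G$-function} if it satisfies a non-zero linear differential equation over $\Q(x)$, and if $|g_j|$ and the common denominator of $g_0,\dots,g_j$ grow at most geometrically. Examples are the series ${}_{s+1}F_s$ and the Lerch functions of any depth, with rational parameters.

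\begin{theorem}[$G$-functions]\label{thm:G}
Let $G\in\Q[[x]]$ be a $G$-function and let $\ee,\lambda\in(0,1]$. There is an effectively computable constant $C_1=C_1(G,\ee,\lambda)$ with the following property. If $x_0\in\Q^\times$ has denominator $H\ge C_1$ and $|x_0|\le H^{-\lambda}$, then
\[
\Big|G(x_0)-\frac pq\Big|\ge H^{-C_1}q^{-(2+\ee)/\lambda}
\]
for all integers $p$ and $q\geq1$ with $p/q\ne G(x_0)$.
\end{theorem}

Until Section~\ref{sec:G}, the letter $C$ denotes effectively computable constants $\geq 2$ which depend only on $a,c$ and may change from line to line. We write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$.

\section{Pad\'e-type approximants and a zero estimate}\label{sec:zero}

The function $F$ is a solution of
\begin{equation}\label{eq:ode}
x(1-x)Y'=A(x)Y+c-1,\qquad A(x)=ax+1-c.
\end{equation}
The solutions of the homogeneous equation are the multiples of $x^{1-c}(1-x)^{c-a-1}$. For $P\in\C[x,X]$ we write
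\[
P=\sum_{j\geq0}P_j(x)\,(X-F(x))^j,\qquad P_j\in\C[[x]].
\]
Given positive integers $n$ and $J$, we call $P$ an \emph{approximant of type $(n,J)$} if $P\ne0$ and $\ord_0P_j\ge n(J-j)$ for $0\le j<J$. The number of linear conditions is
\[
\cN=nJ(J+1)/2.
\]

\begin{lemma}\label{lem:norat}
Equation \eqref{eq:ode} has no solution in $\C(x)$.
\end{lemma}

\begin{proof}
Suppose that it has one. Its difference with $F$ is a Laurent series which solves the homogeneous equation. This difference is zero if $c\notin\Z$, and is rational if $a,c\in\Z$. So $F$ is rational, and by \eqref{eq:ode} its only possible finite pole is $1$. Hence $(a)_j/(c)_j=p(j)$ for large $j$, where $p$ is a polynomial, and $p\neq0$ because $(a)_j\neq0$. The identity $(j+c)p(j+1)=(j+a)p(j)$ then gives $c-a=-\deg p$, which is excluded.
\end{proof}

\begin{proposition}\label{prop:zero}
Let $P\in\C[x,X]$ be non-zero, with $\deg_xP\le D$ and $\deg_XP\le k$. Let $N_0\ge\dots\ge N_k\ge0$ be integers with $\ord_0P_j\ge N_j$. Let $Y$ be a solution of \eqref{eq:ode} near a point $x_0\neq0,1$. Then
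\[
\ord_{x_0}P(x,Y(x))+\sum_{j=0}^kN_j\le(k+1)(D+k).
\]
\end{proposition}

\begin{proof}
Put $m=\deg_XP$ and consider the derivation
\[
\nabla=x(1-x)\partial_x+(AX+c-1)\partial_X.
\]
It does not increase $\deg_X$, and it increases $\deg_x$ by at most $1$. Let $\mathcal M$ be the $\C(x)$-span of the $\nabla^sP$, $s\geq0$. This space is stable under $\nabla$. If it contains a polynomial $R=X^j+rX^{j-1}+\cdots$ with $j\geq1$, it also contains
\[
\nabla R-jAR=\big(x(1-x)r'-Ar+j(c-1)\big)X^{j-1}+\cdots.
\]
The displayed coefficient is non-zero, since otherwise $-r/j$ would solve \eqref{eq:ode}. So $\mathcal M$ contains polynomials of every degree $\le m$, and has dimension $m+1$. Consequently $P,\nabla P,\dots,\nabla^mP$ are linearly independent over $\C(x)$. Their determinant $W$ in the basis $1,X,\dots,X^m$ is a non-zero polynomial of degree at most $(m+1)(D+m/2)$.

For any local solution $Z$ of \eqref{eq:ode}, we get the same determinant in the basis $(X-Z)^j$, and
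\[
\nabla\big(g(x)(X-Z)^j\big)=\big(x(1-x)g'+jAg\big)(X-Z)^j.
\]
For $Z=F$, the column of index $j$ therefore vanishes at $0$ to order at least $N_j$. For $Z=Y$, the column of index $0$ vanishes at $x_0$ to order at least $s-m$, where $s=\ord_{x_0}P(x,Y(x))$. Thus $s$ is finite and
\[
\max(s-m,0)+\sum_{j=0}^mN_j\le(m+1)(D+k/2).
\]
Multiply by $(k+1)/(m+1)\ge1$. As the $N_j$ are non-increasing, we obtain
\[
s-k+\sum_{j=0}^kN_j\le(k+1)(D+k/2).
\]
The result follows, since $k\le k(k+1)/2$.
\end{proof}

\section{Denominators and related estimates}\label{sec:den}

For real $y\geq0$, let $d_y$ be the least common multiple of the positive integers $\le y$, with $d_y=1$ if $y<1$. Chebyshev's estimate gives $d_y\le C^y$. Let $m$ be a common denominator of $a$ and $c$. We shall use the classical fact that $m^{2j}\binom yj\in\Z$ whenever $my\in\Z$. Write $c=c_1/c_2$ in lowest terms and put $\kappa=m^2(c_1+c_2)$. For a given integer $k\geq1$, define
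\[
\Delta_N=\kappa^N\prod_{i=1}^kd_{\kappa N/i},\qquad\text{so that}\qquad \log\Delta_N\le CN\log(2k).
\]

\begin{lemma}\label{lem:den}
{\rm(i)} For $j\geq0$, the number $\kappa^jd_{\kappa j}\,(a)_j/(c)_j$ is an integer.

{\rm(ii)} If $j_1,\dots,j_k\geq0$ and $j_1+\dots+j_k\le N$, then $\prod_i\kappa^{j_i}d_{\kappa j_i}$ divides $\Delta_N$.
\end{lemma}

\begin{proof}
(i) We have $m^{2j}(a)_j/j!\in\Z$ and $j!/(c)_j=c_2^jj!/\prod_{i<j}(c_1+ic_2)$. A prime power $p^e$ divides at most $\lfloor j/p^e\rfloor+1$ factors of this product, and none if $p^e>\kappa j$. So the product divides $j!\,d_{\kappa j}$.

(ii) If the $j_i$ are arranged in non-increasing order, then $j_i\le N/i$.
\end{proof}

\begin{lemma}\label{lem:siegel}
Let $0<\lambda\le1$ and $1\le J\le k\le n$. Let $D$ be the least integer with $(k+1)(D+1)\ge\cN+\lambda n$. There is an approximant $P\in\Z[x,X]$ of type $(n,J)$ with
\[
\deg_xP\le D,\qquad \deg_XP\le k,\qquad \log\|P\|\le C\lambda^{-1}J^3n\log(2k).
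\]
\end{lemma}

\begin{proof}
If $P=\sum p_{il}x^iX^l$, then $P_j=\sum p_{il}\binom ljx^iF^{l-j}$. Only Taylor coefficients of index less than $Jn$ enter the $\cN$ conditions. After multiplication by $\Delta_{Jn}$, these are linear equations in the $p_{il}$ with integer coefficients, by Lemma~\ref{lem:den}. Cauchy's inequality on $|x|=1/2$ bounds the coefficients by $\Delta_{Jn}2^{Jn}C^k\le\exp(CJn\log(2k))$. The number $M$ of unknowns satisfies $\cN+\lambda n\le M\le4J^2n$, so that $\cN/(M-\cN)\le J^2/\lambda$. We conclude by Siegel's lemma.
\end{proof}

We now expand $P$ along a solution of \eqref{eq:ode}. For $x_0\neq0,1$, introduce the local parameter $t$ by
\[
x(t)=x_0\big(1+(1-x_0)t\big),\qquad\text{so that}\qquad 1-x(t)=(1-x_0)(1-x_0t).
\]
The solution with value $\xi$ at $x_0$ is $\xi U(t)+V(t)$, where
\begin{align*}
U(t)&=\big(1+(1-x_0)t\big)^{1-c}(1-x_0t)^{c-a-1},\\
V(t)&=(c-1)\,U(t)\int_0^t\big(1+(1-x_0)w\big)^{c-2}(1-x_0w)^{a-c}\,dw.
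\end{align*}

\begin{lemma}\label{lem:est}
Let $P\in\Z[x,X]$ be an approximant of type $(n,J)$ with $\deg_xP\le D$ and $\deg_XP\le k$. Let $\Xi_s(x_0,\xi)$ be the coefficient of $t^s$ in $P\big(x(t),\xi U(t)+V(t)\big)$.

{\rm(i)} $\Delta_s\Xi_s$ is a polynomial with integer coefficients, of degree at most $D+s$ in $x_0$ and at most $k$ in $\xi$.

{\rm(ii)} For complex $x_0,\xi$, we have
$|\Xi_s|\le\|P\|\,C^{D+k+s}\max(1,|x_0|)^{D+s}\max(1,|\xi|)^k$.

{\rm(iii)} If $|x_0|\le\rho\le1/4$ and $|F(x_0)-\xi|\le\rho^n$, then $|\Xi_s|\le\|P\|\,C^{Jn+k+s}\rho^{Jn}$.
\end{lemma}

\begin{proof}
(i) The coefficients of $t^j$ in $U$ and in $V$ are polynomials in $x_0$ of degree at most $j$. They lie in $\Z[x_0]$ after multiplication by $m^{2j}d_j$, which divides $\kappa^jd_{\kappa j}$. The coefficient of $t^j$ in $x(t)^i$ is $\binom ijx_0^i(1-x_0)^j$. Now apply Lemma~\ref{lem:den}(ii).

(ii) On the disc $|t|\le1/(4\max(1,|x_0|))$ we have $|(1-x_0)t|\le1/2$ and $|x_0t|\le1/4$. So $|U|,|V|\le C$ and $|x(t)|\le3|x_0|/2$ there. Cauchy's inequality gives the bound.

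(iii) For $|x|\le1/2$ we have $|P_j(x)|\le\|P\|C^k$. By the Schwarz lemma, for $|t|\le1/4$,
\[
|P_j(x(t))|\le\|P\|\,C^k(3\rho)^{n\max(J-j,0)}.
\]
Moreover $\xi U+V-F(x(t))=(\xi-F(x_0))U$ has modulus at most $C\rho^n$. Each term of $\sum_jP_j\,(X-F)^j$ is thus at most $\|P\|C^{Jn+k}\rho^{Jn}$ in modulus along the solution. We apply Cauchy's inequality again.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Since $\hh(x_0)=\hh(1/x_0)\ge L$, we have $0<\lambda\le1$. Put
\begin{equation}\label{eq:Jk}
J=8+\lceil18/\ee\rceil,\qquad k=\lceil J/\lambda\rceil.
\end{equation}
Then $k\le(J+1)/\lambda$, and therefore
\begin{equation}\label{eq:Jk2}
J\le\frac{27}\ee,\qquad k\le\frac{28}{\ee\lambda},\qquad \frac{2k}{J-8}\le\frac{2+\ee}\lambda.
\end{equation}
If $C_0\ge2$, then \eqref{eq:hyp} gives $h\ge L\ge L^2/h\ge\ee^{-3}\log4$. Hence $e^{-L/\phi}\le1/4$ and $k\le28h^{4/3}$, so that $\log(2k)\le8\log(h+2)$. Let $n$ be the least integer such that
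\begin{equation}\label{eq:n}
n>\max\Big(\frac{2k^2}\lambda,\ \frac{2k\,\hh(\xi)}{(J-8)L}\Big).
\end{equation}
By \eqref{eq:Jk2},
\[
nL\le L+2k^2h+\frac{2k}{J-8}\,\hh(\xi)\le\frac{2400}{(\ee\lambda)^2}\,h+\frac{2+\ee}\lambda\,\hh(\xi).
\]
It is therefore enough to derive a contradiction from the assumption
\begin{equation}\label{eq:close}
|F(\sigma x_0)-\sigma\xi|\le e^{-nL/\phi}\qquad\text{for all }\sigma\in\Sigma.
\end{equation}

Take $D$ and $P$ from Lemma~\ref{lem:siegel}, so that $(k+1)D<\cN+\lambda n$. Note that $x_0\neq0,1$. Let $s$ be the least index for which the element $\Xi=\Xi_s(x_0,\xi)$ of $K$ is non-zero. By Proposition~\ref{prop:zero}, with $N_j=n\max(J-j,0)$, this index exists and
\[
s\le\lambda n+k(k+1)\le2\lambda n.
\]
We also have $D\le(\lambda/J)(\cN+n)\le\lambda n(J/2+1)$. In particular $D,k,s\le Jn$, and
\[
(D+s)h\le(J/2+3)\,nL.
\]

Apply the product formula to $\Delta_s\Xi$. We use Lemma~\ref{lem:est}(i) at the finite places and (ii) at the embeddings outside $\Sigma$. At the embeddings in $\Sigma$ we use (iii) with $\rho=e^{-L/\phi}$, as \eqref{eq:close} allows. This gives
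\begin{align*}
JnL&\le(D+s)h+k\,\hh(\xi)+\log\Delta_s+\log\|P\|+CJn\\
&\le(J/2+3)\,nL+k\,\hh(\xi)+C\lambda^{-1}J^3n\log(2k).
\end{align*}
Now $J^3\log(2k)\le 8\cdot27^3\,\ee^{-3}\log(h+2)$ and $\lambda L=L^2/h$. So \eqref{eq:hyp} makes the last term at most $nL$, if $C_0$ is large enough. Hence $(J-8)nL\le2k\,\hh(\xi)$, which contradicts \eqref{eq:n}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=\Q$, $x_0=\alpha/\beta$ and $\xi=p/q$. For $C_0$ large we have $|F(x_0)|\le2$. We may assume $|F(x_0)-\xi|\le1$, and then $\hh(\xi)\le\log(3q)$. Theorem~\ref{thm:alg} gives the inequality, because $(3/\lambda)\log3\le100h/(\ee\lambda)^2$. Division by the non-zero rational number $\beta$ preserves irrationality and effective irrationality measures.
\end{proof}

\section{Optimality of the exponent}\label{sec:opt}

We first show that an approximant of minimal degree defines an irreducible curve with exactly $J$ branches close to $X=F(x)$. Put $\psi(J,k)=J(J+1)/(k+1)$.

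\begin{lemma}\label{lem:curve}
Fix integers $1\le J<k$. Let $n$ be large and put $n'=n-k(k+1)$. There is an absolutely irreducible $R\in\Q[x,X]$ with
\[
\deg_XR=k,\qquad \deg_xR=\tfrac12\psi(J,k)\,n+O(1),
\]
such that exactly $J$ of its roots $Z$ in the field of Puiseux series satisfy $\ord_0(Z-F)\ge n'$.
\end{lemma}

\begin{proof}
Put $e=k(k+1)$, assume $n>2e$, and let $D=\lfloor\cN/(k+1)\rfloor$, so that $D\le\frac12\psi(J,k)n$. By linear algebra, there is an approximant $P\in\Q[x,X]$ of type $(n,J)$ with $\deg_xP\le D$ and $\deg_XP\le k$. We have $\ord_0P_J\le e$. Indeed, otherwise we could raise $N_J$ from $0$ to $e+1$ in Proposition~\ref{prop:zero} and get $\cN+e+1\le\cN+e$.

Call a root $Z$ \emph{close} if $\ord_0(Z-F)\ge n'$. By the theory of Newton polygons, the number of close roots of $P$, counted with multiplicity, is the largest $j$ at which $\ord_0P_j+jn'$ is minimal. This quantity is at least $Jn'+e$ for $j<J$, at most $Jn'+e$ for $j=J$, and greater than $Jn'+e$ for $j>J$. So $P$ has exactly $J$ close roots.

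Let $R_i$ be the irreducible factors of $P$ in $\C[x,X]$ which involve $X$, repeated according to multiplicity. Let $D_i$ and $k_i$ be their degrees in $x$ and $X$, and let $J_i$ be their numbers of close roots. Then
\[
\sum D_i\le D,\qquad \sum k_i\le k,\qquad \sum J_i=J.
\]
By the same description of Newton polygons, $R_i$ is an approximant of type $(n',J_i)$ when $J_i\geq1$. So Proposition~\ref{prop:zero} gives, for every $i$,
\begin{equation}\label{eq:Di}
D_i\ge\tfrac12\psi(J_i,k_i)\,n'-k_i.
\end{equation}
We have the identity
\[
\psi(J,k)=J-\frac k{k+1}\Big(J-\frac{J^2}k\Big),
\]
and $\sum J_i^2/k_i\ge J^2/k$ by the Cauchy--Schwarz inequality. If all $k_i$ were at most $k-1$, we would get
\[
\sum_i\psi(J_i,k_i)\ge J-\frac{k-1}k\Big(J-\frac{J^2}k\Big)>\psi(J,k).
\]
For large $n$, this is incompatible with \eqref{eq:Di} and $\sum D_i\le\frac12\psi(J,k)n$. Hence there is a single factor $R=R_1$, with $k_1=k$ and $J_1=J$. Being unique, it can be taken in $\Q[x,X]$. The estimate for $\deg_xR$ follows from \eqref{eq:Di} and $D_1\le D$.
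\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Choose $1\le J<k$ with $J/k>\lambda$ and $2(k+1)/(J+1)>(2-\ee)/\lambda$. Take $R$ from Lemma~\ref{lem:curve} and put $D_1=\deg_xR$. We fix $n$ so large that
\begin{equation}\label{eq:choice}
n'J/D_1>(2-\ee)/\lambda\qquad\text{and}\qquad D_1/k>B.
\end{equation}
Let $\mathcal C$ be the smooth projective model of the curve $R=0$. The functions $x$ and $X$ have degrees $k$ and $D_1$ on $\mathcal C$. Let $\Pi$ be the set of zeros $\pi$ of $x$ with $\ord_\pi(X-F(x))\ge n'\ord_\pi x$. The divisor
\[
\mathcal D=\sum_{\pi\in\Pi}(\ord_\pi x)\,\pi
\]
has degree $J$. It is defined over $\Q$, because $F\in\Q[[x]]$. By the Riemann--Roch theorem, there are an integer $m\geq1$ and a function $t\in\Q(\mathcal C)$ whose divisor of poles is exactly $m\mathcal D$.

For a large integer $b$, choose an algebraic point of $\mathcal C$ at which $t=b$. Let $K$ be its field of definition, and let $x_0,\xi$ be the values of $x,X$ at this point. All its conjugates also satisfy $t=b$, so they approach $\Pi$ as $b\to\infty$. At the points of $\Pi$, the function $x^mt$ is regular and non-zero. Hence, uniformly in $\sigma$,
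\[
|\sigma x_0|\ll b^{-1/m}\qquad\text{and}\qquad |F(\sigma x_0)-\sigma\xi|\ll b^{-n'/m}.
\]
On a curve, the ratio of the heights of the values of two non-constant functions tends to the ratio of their degrees as the height tends to infinity \cite[Proposition~B.3.5]{HS}. Since $\deg t=mJ$, we get
\[
\hh(x_0)\sim\frac k{mJ}\log b\qquad\text{and}\qquad \hh(\xi)\sim\frac{D_1}{mJ}\log b.
\]
In view of $J/k>\lambda$ and \eqref{eq:choice}, all the required inequalities hold for large $b$.
\end{proof}

\section{Extension to $G$-functions}\label{sec:G}

We prove Theorem~\ref{thm:G}. In this section, the constants $C$ depend effectively on $G$, $\ee$ and $\lambda$, and on nothing else. Since $G$ need not satisfy an equation of order one, we add auxiliary variables of large degree. This device comes from Chudnovsky's graded Pad\'e approximation \cite{Ch84} (see also \cite{Zu,FR}) and from N.~Steinmetz \cite{St}.

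We may assume $G\neq0$. Let $r$ be the least order of a homogeneous linear differential equation for $G$ over $\Q(x)$. The column vector $\by=(G,G',\dots,G^{(r-1)})$ satisfies a system $\by'=\mathcal A\by$. Choose $T\in\Z[x]\setminus\{0\}$ such that $T\mathcal A$ has entries in $\Z[x]$. The solutions of the adjoint system $U'=-U\mathcal A$ satisfy $U^{(j)}=U\mathcal B_j$, where $T^j\mathcal B_j$ is a polynomial matrix of degree at most $Cj$. We use two known facts.
\begin{itemize}
\item[(G1)] The coefficients of the matrices $T^j\mathcal B_j/j!$, for $0\le j\le s$, have a common denominator $e_s\le C^{s+1}$.
\item[(G2)] The origin is at worst a regular singularity of the adjoint system, with rational exponents.
\end{itemize}
The first is the theorem of the Chudnovskys \cite{CC}, combined with the stability of Galochkin's condition under duality. The second follows from it by a theorem of N.~Katz. See \cite[Chapters~IV and~VI]{An} and \cite{DGS}.

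\begin{proof}[Proof of Theorem~\ref{thm:G}]
Put $h=\log H$, $L=\lambda h$, $\theta=G(x_0)$ and $\xi=p/q$. Define $J$ and $k$ by \eqref{eq:Jk}. Fix $\rho\in(0,1/3]$ such that $\by$ is holomorphic and $T$ has no zero for $0<|x|\le\rho$. We take $H$ so large that $|x_0|\le\rho/2$. Let $n\geq1$ be an integer, put $N_j=n\max(J-j,0)$, and suppose that
\begin{equation}\label{eq:closeG}
0<|\theta-\xi|\le e^{-nL}.
\end{equation}

\noindent\textbf{Step 1: the approximant.} Let $u=(u_1,\dots,u_r)$ be a row of variables. Put $D=\lfloor\lambda n(J/2+2)\rfloor$, and fix $M$ such that
\[
\binom{M+k+r}r\le\frac{J+3}{J+1}\binom{M+r}r.
\]
We look for a non-zero $P\in\Z[x,u,X]$, of degree at most $D$ in $x$, total degree at most $M$ in $u$ and degree at most $k$ in $X$, such that
\[
P_j(x,u):=\frac1{j!}(\partial_X^jP)\big(x,u,u\by(x)\big)\equiv0\pmod{x^{N_j}}\qquad(0\le j\le k).
\]
There are at most $\cN\binom{M+k+r}r$ equations and at least $\frac{J+4}{J+1}\cN\binom{M+r}r$ unknowns. After clearing denominators, the coefficients of the equations are bounded by $C^n$. Siegel's lemma gives a solution with $\|P\|\le C^n$.

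\medskip

\noindent\textbf{Step 2: the zero estimate.} Let $U(x)$ be the matrix solution of the adjoint system with $U(x_0)=I$. Then $U(x)\by(x)=\by(x_0)$. With a new row of variables $v$, put
\[
\widehat P(x,v,X)=P(x,vU(x),X).
\]
Let $\mathcal E$ be the complex vector space of functions of $x$ spanned by the coefficients of $\widehat P$, viewed as a polynomial in $(v,X)$. Its dimension $m$ satisfies $1\le m\le C$. We claim that
\begin{equation}\label{eq:ord}
h\cdot\ord_{x_0}g\le C(n+h)\qquad\text{for every non-zero }g\in\mathcal E.
\end{equation}

The substitution $u=vU(x)$ acts on the polynomials in $(u,X)$ of the given degrees by a matrix which is holomorphic and invertible at $x_0$. It transforms the derivation
\[
\nabla=T\Big(\partial_x-\sum_i(u\mathcal A)_i\partial_{u_i}\Big)
\]
into $T\partial_x$. Consider the matrix whose rows are the coefficient vectors of $(T\partial_x)^i\widehat P$, for $0\le i<m$. Its minors of order $m$ are constant multiples of $T^{m(m-1)/2}\,\mathrm{Wr}$, where $\mathrm{Wr}$ is the Wronskian of a basis of $\mathcal E$, and they are not all zero. So the matrix with rows $\nabla^iP$, $0\le i<m$, has a non-zero minor $W\in\Z[x]$ of order $m$. By the Cauchy--Binet formula,
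\[
\ord_{x_0}W\ge\ord_{x_0}\mathrm{Wr}\ge\ord_{x_0}g-m.
\]
We have $\|W\|\le C^n$. By Gauss's lemma, $H^{\ord_{x_0}W}$ divides the leading coefficient of $W$. This proves \eqref{eq:ord}.

\medskip

\noindent\textbf{Step 3: a small element of $\mathcal E$.} Expand $\widehat P$ in powers of $v-v_0$, where $v_0=(1,0,\dots,0)$. Choose a monomial $(v-v_0)^\nu$ of least total degree whose coefficient $S(x,X)$ is not identically zero. Write
\[
S=\sum_jS_j(x)(X-\theta)^j.
\]
We have
\[
P_j(x,vU(x))=\frac1{j!}(\partial_X^j\widehat P)\big(x,v,\theta+(v-v_0)\by(x_0)\big).
\]
By the minimality of $\nu$, it follows that
\begin{equation}\label{eq:Sj}
S_j(x)\text{ is the coefficient of }(v-v_0)^\nu\text{ in }P_j(x,vU(x)).
\end{equation}
Next write $S=(X-\xi)^\ell\,\widetilde S$ with $\ell$ maximal, and $\widetilde S=\sum_j\widetilde S_j(x)(X-\theta)^j$. The function $g(x)=\widetilde S(x,\xi)$ is the coefficient of $(v-v_0)^\nu(X-\xi)^\ell$ in $\widehat P$. It is a non-zero element of $\mathcal E$.

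All these functions extend to the universal cover $\Omega$ of the punctured disc $0<|x|\le\rho$, which is a half-plane in the variable $\log x$. We lift $x_0$ by means of the principal logarithm. Put $\omega(x)=(\log x)/x$. By (G2), a fixed fundamental matrix of the adjoint system and its inverse have entries bounded by $C|\omega|^C$ on $\Omega$. Since $|x_0|\ge1/H$, the entries of $U$ are bounded by $H^C|\omega|^C$. We have $|\theta|,|\xi|\le C$, so long division by the monic polynomial $(X-\xi)^\ell$ gives
\begin{equation}\label{eq:triv}
|\widetilde S_j(x)|\le C^nH^C|\omega(x)|^{C_2}\qquad(x\in\Omega),
\end{equation}
for an integer $C_2$ depending only on $G,\ee,\lambda$. If $C_2$ is large enough, \eqref{eq:Sj} also shows that $S_j\,x^{-N_j}\omega^{-C_2}$ is bounded on $\Omega$.

Because $\xi\ne\theta$, we can expand $(X-\xi)^{-\ell}$ in powers of $X-\theta$. So $\widetilde S_j$ is a linear combination of $S_0,\dots,S_j$ with constant coefficients. As the $N_j$ are non-increasing, the holomorphic function $\widetilde S_j\,x^{-N_j}\omega^{-C_2}$ is bounded on $\Omega$ as well. By the Phragm\'en--Lindel\"of principle, it is bounded by its supremum on the boundary $|x|=\rho$. This supremum is at most $C^nH^C$, by \eqref{eq:triv}. On the disc $|x-x_0|\le|x_0|/2$ we deduce that $|\widetilde S_j(x)|\le C^nH^Ce^{-N_jL}$. With \eqref{eq:closeG}, this gives
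\begin{equation}\label{eq:gsmall}
|g(x)|=\Big|\sum_j\widetilde S_j(x)(\xi-\theta)^j\Big|\le C^nH^Ce^{-JnL}.
\end{equation}

\noindent\textbf{Step 4: conclusion.} Let $s=\ord_{x_0}g$ and $\Xi=g^{(s)}(x_0)/s!\neq0$. The function $g$ is a polynomial with integer coefficients in $x$, in $\xi$ and in the entries of $U$, of degrees at most $D$, $k$ and $M$ respectively. By (G1), there is a positive integer $b\le H^C$ such that $e_sb^j\,U^{(j)}(x_0)/j!$ has integer entries for all $j\le s$. So $H^Dq^ke_s^Mb^s\,\Xi$ is a non-zero integer. On the other hand, Cauchy's inequality and \eqref{eq:gsmall} give $|\Xi|\le(2H)^sC^nH^Ce^{-JnL}$. Using \eqref{eq:ord}, we obtain
\[
JnL\le Dh+k\log q+C_3(n+h)\le(J/2+2)\,nL+k\log q+C_3(n+h),
\]
where $C_3$ depends only on $G,\ee,\lambda$.

Assume now that $H$ is so large that $L\ge C_3$. Let $n$ be the least integer such that
\[
n>\max\Big(\frac{C_3}\lambda,\ \frac{2k\log q}{(J-8)L}\Big).
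\]
Then $C_3(n+h)\le2nL$, and we get $(J-8)nL\le2k\log q$, which is false. So \eqref{eq:closeG} fails for this $n$. Since $\xi\neq\theta$, we conclude from \eqref{eq:Jk2} that
\[
|\theta-\xi|>e^{-nL}\ge H^{-C_3-1}q^{-(2+\ee)/\lambda}.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:ex}

Take $\alpha=1$, fix $\gamma$ and $\delta$ as in Theorem~\ref{thm:main}, and let $\beta=(u/v)^m$ with coprime integers $u>v\geq2$. Then $\lambda=\log(u/v)/\log u$ does not depend on $m$, and \eqref{eq:hyp} holds for all large $m$. The table gives the limits, as $m\to\infty$, of the effective irrationality measures of $f(\beta)$. It applies for instance to $\log(1-1/\beta)$ and to $\sum_{k\geq1}\beta^{-k}/(3k+1)$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c||c|c|}
\hline
\beta&\text{Theorem~\ref{thm:main}}&\text{\cite[Theorem~2.1]{KP}}\\ \hline
(4/3)^m&9.63\cdots&\text{does not apply}\\ \hline
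(3/2)^m&5.41\cdots&\text{does not apply}\\ \hline
(10/3)^m&3.82\cdots&22.85\cdots\\ \hline
(5/2)^m&3.51\cdots&8.21\cdots\\ \hline
(7/2)^m&3.10\cdots&4.47\cdots\\ \hline
\end{array}
\]

\begin{thebibliography}{99}
\small
\bibitem{AR} K.~Alladi and M.~L.~Robinson, \emph{Legendre polynomials and irrationality}, J. Reine Angew. Math. 318 (1980), 137--155.
\bibitem{An} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.
\bibitem{Bo81} E.~Bombieri, \emph{On $G$-functions}, in: Recent progress in analytic number theory, Vol.~2, Academic Press, 1981, 1--67.
\bibitem{Bo82} E.~Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. 148 (1982), 255--296.
\bibitem{BM} E.~Bombieri and J.~Mueller, \emph{On effective measures of irrationality for $\sqrt[r]{a/b}$ and related numbers}, J. Reine Angew. Math. 342 (1983), 173--196.
\bibitem{CC} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. 1135, Springer, 1985, 9--51.
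\bibitem{Ch84} G.~V.~Chudnovsky, \emph{On some applications of Diophantine approximations}, Proc. Natl. Acad. Sci. USA 81 (1984), 1926--1930.
\bibitem{Ch26} G.~V.~Chudnovsky, \emph{Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation}, arXiv:2610.28079.
\bibitem{DGS} B.~Dwork, G.~Gerotto and F.~J.~Sullivan, \emph{An introduction to $G$-functions}, Annals of Mathematics Studies 133, Princeton University Press, 1994.
\bibitem{FR} S.~Fischler and T.~Rivoal, \emph{Rational approximations to values of $E$-functions}, arXiv:2312.12043.
\bibitem{Ga} \'E.~Gaudron, \emph{Mesures d'ind\'ependance lin\'eaire de logarithmes dans un groupe alg\'ebrique commutatif}, Invent. Math. 162 (2005), 137--188.
\bibitem{HMV} A.~Heimonen, T.~Matala-aho and K.~V\"a\"an\"anen, \emph{On irrationality measures of the values of Gauss hypergeometric function}, Manuscripta Math. 81 (1993), 183--202.
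\bibitem{HS} M.~Hindry and J.~H.~Silverman, \emph{Diophantine geometry: an introduction}, Graduate Texts in Mathematics 201, Springer, 2000.
\bibitem{KP} M.~Kawashima and A.~Po\"els, \emph{Pad\'e approximation for a class of hypergeometric functions and parametric geometry of numbers}, arXiv:2202.10782.
\bibitem{LJZ} J.~Liu, K.~Jiang and P.~Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, arXiv:2610.10192.
\bibitem{Ma} K.~Mahler, \emph{On the approximation of logarithms of algebraic numbers}, Philos. Trans. Roy. Soc. London Ser.~A 245 (1953), 371--398.
\bibitem{OA} OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint, 24 September 2026.
\bibitem{St} N.~Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. 368 (1986), 134--141.
\bibitem{Zu} W.~Zudilin, \emph{On a measure of irrationality for values of $G$-functions}, Izv. Math. 60 (1996), 91--118.
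\end{thebibliography}

\end{document}
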